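\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\crad}{cr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}

\begin{document}
\title[Diameters and crystallographic groups]{Diameters of finite Cayley graphs\\ and crystallographic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

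\begin{abstract}
The crystallographic radius of a finite Cayley graph is the largest $R$ such that its relations of length at most $R$ are all satisfied by generators of some crystallographic group. We prove that this radius equals the diameter up to polylogarithmic factors, apart from an error term coming from the non-abelian chief factors. The error term is polylogarithmic for solvable groups, and for all finite groups if Babai's conjecture holds. We deduce a gap theorem: either a finitely presented group has a finite-index subgroup mapping onto $\Z$, or its finite solvable quotients (under Babai's conjecture, all its finite quotients) have polylogarithmic diameter. There is no such gap for finitely generated groups.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture of Babai \cite{BS92} asserts that every connected Cayley graph of a non-abelian finite simple group $T$ has diameter $(\log|T|)^{O(1)}$. For groups of Lie type of bounded rank this follows from the work of Helfgott \cite{Hel08}, Breuillard--Green--Tao \cite{BGT11} and Pyber--Szab\'o \cite{PS16}. For general finite groups there is an evident obstruction. A \emph{crystallographic group}, that is, a discrete cocompact group of isometries of $\R^d$ with $d\geq1$, has polynomial growth, and so its finite quotients have large diameter. Cyclic groups, dihedral groups and the perfect groups $(\Z/m\Z)^4\rtimes\Alt(5)$ all arise in this way.

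Two lines of work suggest that there is no other obstruction. Breuillard and Tointon \cite{BT16} proved that if a Cayley graph of $G$ has diameter at least $|G|^\varepsilon$, then $G$ has a large quotient with an abelian subgroup of $\varepsilon$-bounded index. At the other end of the scale, Eberhard--Maini--Sabatini--Tracey \cite{EMST26} bounded the diameter of any finite group in terms of its composition factors and the largest exponent of a normal abelian section. Sabatini \cite{Sab26} then obtained a polylogarithmic bound for quasirandom groups, where that exponent can be huge.

These results leave open the range between $(\log|G|)^{O(1)}$ and $|G|^{o(1)}$. In this range the answer cannot depend on the group alone: Eberhard and Sabatini \cite{ES26} found groups that are expanders for one generating set and have super-polylogarithmic diameter for another. So we ask: \emph{what forces a finite Cayley graph to have super-polylogarithmic diameter?} We answer this question, up to the contribution of the non-abelian chief factors, by means of the following invariant.

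\begin{definition}
Let $G=\langle S\rangle$ be a nontrivial finite group and let $F$ be the free group on $S$. A \emph{relation} is an element of $F$ with trivial image in $G$. For an integer $R\geq0$, let $G_R$ be the quotient of $F$ by the normal closure of the relations of length at most $R$. The \emph{crystallographic radius} $\crad(G,S)$ is the largest $R$ such that $G_R$ has a crystallographic quotient.
\end{definition}

We write $\diam(G,S)$ for the diameter of the Cayley graph, and $\diam(G)$ for its maximum over all generating sets. Put
$$ \delta(G) \> := \> \max_B \ \max\{\diam(B),\ \diam(G/C_G(B))\}, $$
where $B$ runs over the non-abelian chief factors of $G$, and put $\delta(G)=1$ if $G$ is solvable.

\begin{theorem}\label{thMain}
If $G=\langle S\rangle$ is a nontrivial finite group, then
$$ \tfrac12\crad(G,S) \> \leq \> \diam(G,S) \> \ll \> \crad(G,S)\,(\log|G|)^{10}+\delta(G)^2(\log|G|)^{26}. $$
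\end{theorem}

The implied constant is absolute, and in particular independent of $|S|$. The theorem is unconditional and its proof does not use the classification of finite simple groups. It determines the diameter of every Cayley graph of a solvable group up to a polylogarithmic factor. The same is true whenever $\delta(G)$ is polylogarithmic. This is known when the non-abelian chief factors are products of boundedly many simple groups of bounded Lie rank, and in general it follows from Babai's conjecture, on which we make no progress (see Proposition~\ref{propDelta}). Unlike in \cite{BT16}, the virtually abelian group that we find is a quotient of $G_R$ and not of $G$. Once $R$ is large enough, its dimension is at most $2\log|G|/\log R$ (Proposition~\ref{propInf}).

The plan of the proof comes from \cite{Sab26}. There one descends through the solvable radical, and treats an abelian layer by conjugation if it is non-central and by commutators if it is central. Quasirandomness makes both steps efficient and bounds the number of layers. We keep this alternative, but apply it to characters. A layer that is expensive to cross has a nontrivial character that is small on all short elements. If the layer above moves this character, we construct an infinite group satisfying the short relations of $G$. If it fixes the character, then composing with the commutator map gives a character of the same kind one layer higher. This last step changes the scale only by a factor $3$. That is essential, because it may have to be repeated about $\log\log|G|$ times.\\

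Our main application concerns the finite quotients of a fixed group $\Gamma$. Recall that $\Gamma$ is \emph{virtually indicable} if some subgroup of finite index maps onto $\Z$. If $\Gamma$ is finitely generated and not virtually indicable, then by \cite{BT16} its finite quotients $G$ have diameter $|G|^{o(1)}$, and Khukhro and Valette \cite{KV17} proved a converse. For finitely presented groups there is a much wider gap.

\begin{theorem}\label{thGap}
Let $\Gamma=\langle S\rangle$ be a finitely presented group, with $S$ finite.
\begin{itemize}
\item[(a)] If $\Gamma$ is virtually indicable, then for some $\alpha>0$ it has arbitrarily large finite quotients $G$ with $\diam(G,S)\geq|G|^\alpha$.
\item[(b)] Otherwise, every nontrivial finite quotient $G$ of $\Gamma$ satisfies
$$ \diam(G,S) \> \ll_{\Gamma,S} \> \delta(G)^2(\log|G|)^{26}. $$
In particular the finite solvable quotients have polylogarithmic diameter, and if Babai's conjecture holds then all finite quotients do.
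\end{itemize}
\end{theorem}

Part (a) is known \cite{KV17} and is included for contrast. Part (b) is false for finitely generated groups, where $|G|^{o(1)}$ cannot be improved even for solvable quotients (Example~\ref{exFG}).

The spectral gap of a Cayley graph is $\gg |S|^{-1}\diam(G,S)^{-2}$ \cite{DS93}, so the quotients in the last sentence of (b) have spectral gap at least $(\log|G|)^{-O(1)}$. A group with property $(\tau)$ is not virtually indicable, and we obtain a converse up to logarithms for these quotients. This should be compared with the criterion of Lackenby \cite{Lac06}, which detects virtual indicability of a finitely presented group from a Cheeger constant smaller than $c|G|^{-1/2}$.

A second application concerns presentations. It is classical that a group of diameter $D$ is defined by its relations of length at most $2D+1$. Theorem~\ref{thMain} shows that this is nearly optimal.

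\begin{corollary}\label{corPres}
If a nontrivial finite group $G$ has a presentation on $S$ whose relators have length at most $R$, then
$$ \diam(G,S) \> \ll \> R\,(\log|G|)^{10}+\delta(G)^2(\log|G|)^{26}. $$
\end{corollary}

In Section~\ref{secPre} we collect the background and construct a normal series with short generators. In Section~\ref{secInf} we show that, for large $R$, the group $G_R$ is either finite or has a crystallographic quotient. Section~\ref{secFin}, the core of the paper, bounds the diameter when $G_R$ is finite. The statements above are deduced in Section~\ref{secQuo}.

\vspace{0.1cm}\noindent
{\bfseries Notation.}
Both $f\ll g$ and $f=O(g)$ mean $f\leq Cg$, with $C$ absolute unless subscripts say otherwise. Generating sets may have repetitions. We write $|g|$ for word length with respect to $S\cup S^{-1}$, and $N[a]=\{g\in N:|g|\leq a\}$ for a subgroup $N$ of $G$. Commutators are $[x,y]=xyx^{-1}y^{-1}$, and $\E$ denotes an average over a finite set. The pair $(G,S)$ is fixed until the end of Section~\ref{secFin}, and
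$$ L:=\lfloor\log_2|G|\rfloor+1,\qquad \delta:=\delta(G),\qquad \lambda:=2^{42}L^{15}\delta^2 . $$
Thus $2^L>|G|$. No attempt was made to optimize constants or exponents.

\section{Preliminaries}\label{secPre}

\subsection{Words and normal closures}

\begin{lemma}[Schreier]\label{lemSch}
Let $H$ be a group with a symmetric generating set $X$, and let $M\unlhd H$. If every coset of $M$ contains a product of at most $a$ elements of $X$, then $M$ is generated by products of at most $2a+1$ elements of $X$.
\end{lemma}
\begin{proof}
Take the Schreier generators of a transversal made of such products.
\end{proof}

In particular $G_R=G$ for $R>2\diam(G,S)$. Since $G_0=F$ maps onto $\Z$, the crystallographic radius is well defined, and the lower bound in Theorem~\ref{thMain} follows. We also obtain, for $H$ finite,
\begin{equation}\label{eqExt}
\diam(H)+1 \> \leq \> (2\diam(H/M)+1)(\diam(M)+1).
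\end{equation}

The next lemma is a finite form of an argument of Milnor \cite{Mil68}.

\begin{lemma}\label{lemMil}
Let $E$ be a quotient of $G_R$, and let $Y\subseteq E$ consist of elements of length at most $a$. If $2L(a+2L)\leq R$, then the normal closure of $Y$ is generated by the elements $gyg^{-1}$ with $y\in Y$ and $|g|<L$. For $E=G$ this holds for every $a$.
\end{lemma}
\begin{proof}
Let $E_i=\langle gyg^{-1}:y\in Y,\ |g|\leq i\rangle$ and $E_{-1}=1$. If $E_i=E_{i-1}$ for some $0\leq i<L$, then this subgroup is normal and we are done. Otherwise, for each such $i$ choose one of the generators $y_i$ of $E_i$ outside $E_{i-1}$. The $2^L$ products $y_0^{e_0}\cdots y_{L-1}^{e_{L-1}}$ with $e_i\in\{0,1\}$ are distinct in $E$, as one sees from the last index where two of them differ. They are represented by words of length at most $R/2$. Two of these words have the same image in $G$, hence also in $E$, a contradiction. The last claim holds because $G$ is a quotient of every $G_R$.
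\end{proof}

\subsection{Crystallographic groups}

An infinite group is \emph{just infinite} if all its nontrivial normal subgroups have finite index. By Zorn's lemma, every infinite finitely generated group has a just infinite quotient.

\begin{lemma}\label{lemCry}
A finitely generated, virtually abelian, just infinite group $E$ is crystallographic. Every element of $E$ that centralizes a subgroup of finite index is a translation.
\end{lemma}
\begin{proof}
Let $A\unlhd E$ be abelian of finite index and let $\Lambda=C_E(A)$. By Schur's theorem $\Lambda'$ is finite. As $E$ has no nontrivial finite normal subgroup, $\Lambda$ is abelian and torsion-free. So $\Lambda\cong\Z^d$ is a self-centralizing normal subgroup of finite index, and by a classical theorem of Zassenhaus $E$ is crystallographic with translation subgroup $\Lambda$. An element that centralizes a finite-index subgroup of $\Lambda$ centralizes $\Lambda$, and so lies in it.
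\end{proof}

\subsection{A normal series with short generators}

We use the following result of \cite{Gla89}.

\begin{theorem}[Glasby]\label{thGla}
A finite solvable group of composition length $n\geq1$ has derived length at most $3\log_2n+9$.
\end{theorem}

So the solvable sections of $G$ have derived length at most $3\log_2L+9$. Taking iterated commutators to find short generators is a familiar device, see for instance \cite{Wil11,EMST26}. We use it in the following form. Let $\K_0$ consist of $G$ and the centralizers $C_G(B)$ of the non-abelian chief factors, and let
$$ \K_{i+1}:=\{[M,N]:M,N\in\K_i\},\qquad k:=\lceil\log_2L\rceil+\lfloor3\log_2L+9\rfloor . $$
Note that $4^k\leq2^{20}L^8$.

\begin{lemma}\label{lemPerf}
Every perfect normal subgroup $P$ of $G$, including $P=1$, belongs to $\K_k$.
\end{lemma}
\begin{proof}
Take a chief series through $P$, and let $B_1,\ldots,B_n$ be its non-abelian factors above $P$, so that $n<L$. Extend the list $C_G(B_1),\ldots,C_G(B_n)$ by copies of $G$ to length $2^{\lceil\log_2L\rceil}$. All its members contain $P$. Taking commutators in pairs $\lceil\log_2L\rceil$ times, we obtain $K\in\K_{\lceil\log_2L\rceil}$ with $P\leqslant K\leqslant\bigcap_iC_G(B_i)$.

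Intersect $K$ with the chief series. Each resulting factor above $P$ embeds either in an abelian chief factor or in some $B_i$, and in the second case it is centralized by $K$. So all these factors are abelian and $K/P$ is solvable. By Theorem~\ref{thGla}, $P$ is the term of index $\lfloor3\log_2L+9\rfloor$ in the derived series of $K$.
\end{proof}

We now fix a series $G=N_0>N_1>\cdots>N_h=1$ of normal subgroups of $G$. If $N_j$ is not perfect, then $N_{j+1}=N_j'$. If $N_j\neq1$ is perfect, then $N_{j+1}$ is a maximal $G$-invariant proper subgroup of $N_j$, so that $N_j/N_{j+1}$ is a non-abelian chief factor. Clearly $h<L$.

\begin{proposition}\label{propSer}
Each $N_j$ is generated by $N_j[\lambda]$. If $N_j/N_{j+1}$ is non-abelian, then every coset of $N_{j+1}$ in $N_j$ meets $N_j[\lambda]$.
\end{proposition}
\begin{proof}
Suppose that $M,N\unlhd G$ are generated by elements of length at most $a$. Then $[M,N]$ is the normal closure of the commutators of these generators, so by Lemma~\ref{lemMil} it is generated by elements of length at most $4a+2L$. After $i$ steps of this kind the bound is at most $4^i(a+L)$.

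By Lemma~\ref{lemSch}, the members of $\K_0$ are generated by elements of length at most $2\delta+1$. By Lemma~\ref{lemPerf}, every perfect $N_j$ is then generated by elements of length at most
$$ 4^k(2\delta+1+L)\leq\lambda_0:=2^{22}L^9\delta . $$
For such $j<h$ we have $\diam(N_j/N_{j+1})\leq\delta$, so every coset of $N_{j+1}$ in $N_j$ meets $N_j[\delta\lambda_0]$. By Lemma~\ref{lemSch}, $N_{j+1}$ is generated by elements of length at most $3\delta\lambda_0$. Every term of the series is obtained from $G$, or from one of these subgroups $N_{j+1}$, by at most $3\log_2L+9$ derived steps. It is therefore generated by elements of length at most $2^{18}L^6(3\delta\lambda_0+L)\leq\lambda$.
\end{proof}

\section{Infinite groups satisfying the short relations}\label{secInf}

Here we prove that $G_R$ can be infinite only for a crystallographic reason.

\begin{proposition}\label{propInf}
If $R\geq2L\lambda$, then every just infinite quotient $E$ of $G_R$ is crystallographic. If moreover $R\geq(4L\lambda)^2$, then $E$ has dimension at most $2\log|G|/\log R$.
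\end{proposition}
\begin{proof}
Put $a_i=4^i(2\delta+1+3L)-3L$. Then $a_0=2\delta+1$, $a_{i+1}\geq4(a_i+2L)$ and $a_k+2L\leq\lambda$. Say that $N\unlhd G$ is \emph{$a$-visible} if there is a word of length at most $a$ whose image in $G$ lies in $N$ and whose image in $E$ is nontrivial.

Every $N\in\K_0$ is $a_0$-visible. Indeed, by Lemma~\ref{lemSch} the kernel of $F\to G/N$ is generated by words of length at most $a_0$, and if they were all trivial in $E$ then $E$ would be finite. On the other hand, the trivial subgroup lies in $\K_k$ by Lemma~\ref{lemPerf}, and it is not $a_k$-visible because $a_k\leq R$. Hence there are $i<k$ and $a_i$-visible subgroups $M,N\in\K_i$ such that $[M,N]$ is not $a_{i+1}$-visible.

Let $y$ and $z$ be words witnessing the visibility of $M$ and $N$, and let $Y$ and $Z$ be their normal closures in $E$. By Lemma~\ref{lemMil}, $Y$ and $Z$ are generated by conjugates of $y$ and $z$, respectively, of length at most $a_i+2L$. The commutator of a conjugate of $y$ and a conjugate of $z$ of this kind is a word of length at most $a_{i+1}$ with image in $[M,N]$, so it is trivial in $E$. Thus $Y$ and $Z$ commute. Both have finite index, so $Y\cap Z$ is an abelian subgroup of finite index. By Lemma~\ref{lemCry}, $E$ is crystallographic and $Y$ consists of translations.

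Let $d$ be the dimension of $E$. Since $Y$ has finite index, there are linearly independent translations $y_1,\ldots,y_d$ of length at most $\lambda$. Suppose that $R\geq(4L\lambda)^2$, and put $d'=\min\{d,L\}$ and $m=\lfloor R/(2L\lambda)\rfloor\geq\sqrt R$. The products $y_1^{e_1}\cdots y_{d'}^{e_{d'}}$ with $0\leq e_i<m$ are distinct and are represented by words of length at most $R/2$. These words are then distinct in $G$, so $m^{d'}\leq|G|<2^L$. It follows that $d'=d$ and $R^{d/2}\leq|G|$.
\end{proof}

\section{Diameter of groups with short presentations}\label{secFin}

The purpose of this section is to prove the following.

\begin{theorem}\label{thFin}
If $R\geq\lambda$ and $G_R$ is finite, then $\diam(G,S)\ll L^{10}R$.
\end{theorem}

Throughout the section we assume these hypotheses, and we put
$$ t:=1000R,\qquad R_1:=5Lt . $$
Note that $L\leq\lambda\leq R$.

\subsection{Flat characters}

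A \emph{character} of a group is a homomorphism to $\R/\Z$, and $\|\cdot\|$ denotes the distance to $0$ in $\R/\Z$. A character $\psi$ of $M\unlhd G$ is \emph{flat at scale $a$} if $\|\psi(y)\|\leq1/4$ for all $y\in M[a]$. In this case it has a unique lift $\widetilde\psi\colon M[a]\to[-1/4,1/4]$, and
\begin{equation}\label{eqLift}
\widetilde\psi(yz)=\widetilde\psi(y)+\widetilde\psi(z)\qquad\text{whenever } y,z,yz\in M[a],
\end{equation}
because the two sides differ by an integer of absolute value at most $3/4$. Lifting small characters is a standard tool of additive number theory, used for instance in Konyagin's work \cite{Kon92} on Waring's problem modulo a prime.

\begin{lemma}\label{lemFlat}
If $M\unlhd G$ has no nontrivial character flat at scale $a$, then every coset of $M'$ in $M$ meets $M[4L^3a]$.
\end{lemma}
\begin{proof}
Write $A=M/M'$ additively, and let $Y$ be the image of $M[a]$. Let $Y_0\subseteq Y$ be maximal subject to having distinct subset sums. Then $|Y_0|<L$, and every element of $Y$ is a combination of $Y_0$ with coefficients $0,\pm1$. So for each nontrivial character $\chi$ of $A$ there is $y\in Y_0$ with $\|\chi(y)\|>1/(4L)$.

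Let $\nu$ be the law of $\sum_{y\in Y_0}n_yy$, with the $n_y$ independent and uniform in $\{0,\ldots,4L-1\}$. The bound $|\E_{0\leq n<J}\,e^{2\pi in\theta}|\leq(2J\|\theta\|)^{-1}$ gives $|\widehat\nu(\chi)|\leq1/2$ for all nontrivial $\chi$. Since $2^L>|A|$, Fourier inversion shows that the $L$-fold convolution of $\nu$ has full support. Hence every element of $A$ is a sum of at most $4L^3$ elements of $Y$.
\end{proof}

It remains to show that flat characters do not exist at large scales.

\subsection{The non-central case}

The next proposition takes the place of the affine conjugating trick in \cite{Sab26}. Its last two steps are a local version of the classical fact that cohomology vanishes in the presence of a normal subgroup without fixed vectors.

\begin{proposition}\label{propKey}
Let $N=N_j$ and $M=N_{j+1}$. Every character $\psi$ of $M$ that is flat at scale $R_1$ is invariant under conjugation by $N$.
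\end{proposition}
\begin{proof}
Suppose not. By Proposition~\ref{propSer} there are $x_0\in N[\lambda]$ and $m_0\in M[\lambda]$ with $\psi(x_0m_0x_0^{-1})\neq\psi(m_0)$. We will construct an affine action of $G_R$ with a nontrivial translation, which is impossible as $G_R$ is finite.

\smallskip\noindent
\emph{Step 1: a representation of $G_R$ up to scale $t$.}
Let $U(b)$ be the real vector space with generators $[y]$ for $y\in M[b]$, and relations $[yz]=[y]+[z]$ whenever $y,z,yz\in M[b]$. For $b\geq4Lt$, let $V(b)\subseteq U(b)$ be the span of the $[y]$ with $y\in M[4t]$. We have $\dim V(b)<L$. Indeed, given $y_1,\ldots,y_L\in M[4t]$, two of their $2^L$ ordered subproducts are equal. All partial products lie in $M[b]$, so this gives a nontrivial linear relation among $[y_1],\ldots,[y_L]$.

The natural map $V(b)\to V(b+2)$ is onto, so it is an isomorphism for some $b$ with $4Lt\leq b\leq4Lt+2L$. Fix this $b$ and identify the two spaces. For $a\leq4t$, let $V_a\subseteq V(b)$ be the span of the $[y]$ with $y\in M[a]$. Conjugation by $s\in S\cup S^{-1}$ induces a linear map $U(b)\to U(b+2)$, and therefore a linear map
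$$ c_s\colon V_{4t-2}\to V(b),\qquad c_s[y]=[sys^{-1}]\quad(y\in M[4t-2]). $$
Choose $a$ with $t\leq a\leq t+2L-2$ and $V_a=V_{a+2}$, and put $W=V_a$. The maps $c_s$ and $c_{s^{-1}}$ preserve $W$ and are mutually inverse on it, so they define a representation $\rho\colon F\to\GL(W)$.

If $w$ is a word of length at most $t$ and $y\in M[a]$, then $\rho(w)[y]=[wyw^{-1}]$, because all the intermediate conjugates lie in $M[4t-2]$. In particular $\rho$ kills the relations of length at most $t$. This has two consequences. First, $\rho(F)$ is a quotient of $G_R$, and so is finite. Second, for $g\in G[t/2]$ we can define $\rho(g)$ using any word of length at most $t/2$ that represents $g$, and then $\rho(g_1\cdots g_n)=\rho(g_1)\cdots\rho(g_n)$ whenever $\sum_i|g_i|\leq t/2$.

Define $\varphi\colon M[t]\to W$ by $\varphi(y)=[y]$. Then
\begin{align}
\varphi(yz)&=\varphi(y)+\varphi(z) &&\text{if } y,z,yz\in M[t],\label{eqA}\\
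\varphi(gyg^{-1})&=\rho(g)\varphi(y) &&\text{if } g\in G[t/2] \text{ and } y,gyg^{-1}\in M[t],\label{eqB}\\
\rho(m)&=1 &&\text{if } m\in M[t/2].\label{eqC}
\end{align}
The last property holds because $[mym^{-1}]=[y]$ in $U(b)$ for $y\in M[a]$. Since $b\leq R_1$, by (\ref{eqLift}) the lift $\widetilde\psi$ defines a linear form on $U(b)$. This form separates $[x_0m_0x_0^{-1}]$ from $[m_0]$, so $\rho(x_0)\varphi(m_0)\neq\varphi(m_0)$.

\smallskip\noindent
\emph{Step 2: removing the fixed vectors.}
Give $W$ a $\rho(F)$-invariant inner product. Let $W_i$ be the space of vectors fixed by $N[i]$. As $\dim W<L$, there is $i$ with $\lambda\leq i\leq\lambda+2L$ and $W_i=W_{i+2}$. We have $\rho(s)W_{i+2}\subseteq W_i$ for $s\in S\cup S^{-1}$, so $W_i$ is $F$-invariant. Replace $W$ by $W_i^\perp$ and $\varphi$ by its orthogonal projection, and put $X=N[i]\subseteq N[3R]$. Properties (\ref{eqA})--(\ref{eqC}) still hold, we have $\varphi(m_0)\neq0$, and no nonzero vector of $W$ is fixed by $X$. Therefore the operator
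$$ \Delta:=\sum_{x\in X}(1-\rho(x))^*(1-\rho(x)) $$
is invertible.

If $N/M$ is abelian, then by (\ref{eqC}) every $\rho(y)$ with $y\in N[100R]$ commutes with $\rho(x)$ and $\rho(x)^*=\rho(x)^{-1}$ for $x\in X$, and so with $\Delta$. If $N/M$ is non-abelian, then we use Proposition~\ref{propSer} to fix a section $\sigma\colon N/M\to N[\lambda]$.

\smallskip\noindent
\emph{Step 3: extending $\varphi$ to $N$.}
Call a map $\beta\colon N[c]\to W$ a \emph{cocycle} if $\beta(yz)=\beta(y)+\rho(y)\beta(z)$ whenever $y,z,yz\in N[c]$. We construct a cocycle $\beta$ on $N[100R]$ that agrees with $\varphi$ on $M[100R]$. All the elements of $M$ that appear in this step have length less than $t$.

If $N/M$ is abelian, put
$$ \beta(y):=-\Delta^{-1}\sum_{x\in X}(1-\rho(x))^*\varphi([x,y]). $$
The identity
\begin{equation}\label{eqComm}
[x,yz]=[x,y]\cdot y[x,z]y^{-1},
\end{equation}
together with (\ref{eqA}) and (\ref{eqB}), shows that each map $y\mapsto\varphi([x,y])$ is a cocycle. By the commutation property in Step 2, so is $\beta$. For $y\in M[100R]$ we have $\varphi([x,y])=(\rho(x)-1)\varphi(y)$, and hence $\beta(y)=\varphi(y)$.

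If $N/M$ is non-abelian, put
$$ \beta(y):=\E_{u\in N/M}\ \varphi\big(y\sigma(u)\sigma(yu)^{-1}\big). $$
This equals $\varphi(y)$ for $y\in M[100R]$. It is a cocycle by (\ref{eqA}), (\ref{eqB}) and the identity
$$ yz\sigma(u)\sigma(yzu)^{-1}=y\big(z\sigma(u)\sigma(zu)^{-1}\big)y^{-1}\cdot y\sigma(zu)\sigma(yzu)^{-1}. $$

\smallskip\noindent
\emph{Step 4: the affine action.}
For $g\in G[R]$ define
$$ \gamma_g(y):=\rho(g)\beta(g^{-1}yg)-\beta(y). $$
This is a cocycle on $N[98R]$, and it vanishes on $M[98R]$ by (\ref{eqB}). We claim that there is $v_g\in W$ with
\begin{equation}\label{eqCob}
\gamma_g(y)=(1-\rho(y))v_g\qquad\text{for all } y\in N[10R].
\end{equation}

Suppose that $N/M$ is abelian. For $x\in X$ we have $xy=[x,y]yx$ with $[x,y]\in M[26R]$, so $\gamma_g(xy)=\gamma_g(yx)$. Expanding both sides gives
$$ (1-\rho(x))\gamma_g(y)=(1-\rho(y))\gamma_g(x). $$
Applying $(1-\rho(x))^*$ and summing over $x$, we obtain (\ref{eqCob}) with
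$$ v_g=\Delta^{-1}\sum_{x\in X}(1-\rho(x))^*\gamma_g(x). $$
Suppose that $N/M$ is non-abelian. Then $y\sigma(u)\in M[12R]\,\sigma(yu)$, so
$$ \gamma_g(y)+\rho(y)\gamma_g(\sigma(u))=\gamma_g(\sigma(yu)). $$
Averaging over $u$, we obtain (\ref{eqCob}) with $v_g=\E_u\,\gamma_g(\sigma(u))$. This proves the claim.

Since $X$ fixes no nonzero vector, $v_g$ is determined by the values of $\gamma_g$ on $X$. Let $g,g',gg'\in G[R]$ and $x\in X$. Then $g^{-1}xg\in N[5R]$, and
$$ \gamma_{gg'}(x)=\gamma_g(x)+\rho(g)\gamma_{g'}(g^{-1}xg)=(1-\rho(x))\big(v_g+\rho(g)v_{g'}\big). $$
Hence $v_{gg'}=v_g+\rho(g)v_{g'}$. In other words, the affine maps $\alpha(g)\colon v\mapsto\rho(g)v+v_g$ satisfy $\alpha(gg')=\alpha(g)\alpha(g')$ whenever $g,g',gg'\in G[R]$.

Let $F$ act on $W$ through $s\mapsto\alpha(s)$. By induction on the length, a word of length at most $R$ with image $g\in G$ acts as $\alpha(g)$. So the action factors through $G_R$. Finally, $\rho(m_0)=1$ and
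$$ \gamma_{m_0}(x)=\beta(m_0^{-1}xm_0)-\beta(x)=-(1-\rho(x))\varphi(m_0)\qquad(x\in X). $$
Thus $\alpha(m_0)$ is the translation by $-\varphi(m_0)\neq0$, which has infinite order. This is the desired contradiction.
\end{proof}

\subsection{The central case}

For each $j$, let $n(j)$ be the number of consecutive abelian factors of the series lying immediately above $N_j$. By Theorem~\ref{thGla} we have $n(j)\leq3\log_2L+9$, and so $3^{n(j)}\ll L^5$.

\begin{proposition}\label{propNoFlat}
No nontrivial character of $N_j$ is flat at scale $3^{n(j)}R_1$.
\end{proposition}
\begin{proof}
We use induction on $j$. Let $\psi$ be a character of $N_j$ that is flat at this scale.

If $j=0$, then $s\mapsto\widetilde\psi(s)$ defines a homomorphism $F\to\R$, which by (\ref{eqLift}) kills the relations of length at most $R$. As $G_R$ is finite this homomorphism is trivial, and so is $\psi$.

Let $j\geq1$, $N=N_{j-1}$ and $M=N_j$. By Proposition~\ref{propKey}, $\psi$ is $N$-invariant.

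Suppose first that $M=N'$, so that $n(j)=n(j-1)+1$. By (\ref{eqComm}) and invariance, $\psi([x,y])$ is a character of $N$ in the variable $y$. Since $[x,y]^{-1}=[y,x]$, it is also a character in $x$. If $x\in N[\lambda]$ and $y\in N[3^{n(j-1)}R_1]$, then
$$ |[x,y]|\leq2\lambda+2\cdot3^{n(j-1)}R_1\leq3^{n(j)}R_1 . $$
So for $x\in N[\lambda]$ the character $y\mapsto\psi([x,y])$ is flat at scale $3^{n(j-1)}R_1$, and by induction it is trivial. As $N[\lambda]$ generates $N$, we deduce that $\psi$ vanishes on all commutators, and hence on $M$.

Suppose now that $N$ is perfect. Choose a section $\sigma\colon N/M\to N[\lambda]$ with $\sigma(1)=1$, and put $c(u,v)=\widetilde\psi(\sigma(u)\sigma(v)\sigma(uv)^{-1})$. We evaluate $\widetilde\psi$ at $\sigma(u)\sigma(v)\sigma(w)\sigma(uvw)^{-1}$ in two ways. By (\ref{eqLift}) and invariance we obtain the identity of real numbers
$$ c(u,v)+c(uv,w)=c(v,w)+c(u,vw). $$
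Averaging over $w$ gives $c(u,v)=f(u)+f(v)-f(uv)$, where $f(u)=\E_w\,c(u,w)$. It follows that
$$ m\sigma(u)\mapsto\psi(m)+f(u)\pmod 1\qquad(m\in M,\ u\in N/M) $$
is a character of $N$ extending $\psi$. Since $N$ is perfect, $\psi$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thFin}]
Every coset of $N_{j+1}$ in $N_j$ contains an element of length $O(L^9R)$. For a non-abelian factor this follows from Proposition~\ref{propSer}. For an abelian factor it follows from Proposition~\ref{propNoFlat} and Lemma~\ref{lemFlat}, applied with $a=3^{n(j)}R_1\ll L^6R$. Every element of $G$ is a product of $h<L$ such elements.
\end{proof}

\section{Diameter of finite quotients}\label{secQuo}

\subsection{Proof of Theorem~\ref{thMain} and Corollary~\ref{corPres}}

\begin{proof}[Proof of Theorem~\ref{thMain}]
The lower bound was noted after Lemma~\ref{lemSch}. Let $R=\max\{\crad(G,S)+1,\,2L\lambda\}$. Then $G_R$ has no crystallographic quotient. By Proposition~\ref{propInf} it has no just infinite quotient, so it is finite. Theorem~\ref{thFin} gives
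$$ \diam(G,S)\ll L^{10}R\ll L^{10}\crad(G,S)+L^{26}\delta^2, $$
and $L\ll\log|G|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corPres}]
We have $G_R=G$, so $\crad(G,S)<R$.
\end{proof}

\subsection{The non-abelian chief factors}

To estimate $\delta(G)$ we use the following known bounds.

\begin{theorem}\label{thKnown}
Let $T$ be a non-abelian finite simple group and let $H$ be a nontrivial finite group.
\begin{itemize}
\item[(i)] {\rm\cite{BS92}} We have $\diam(T^n)\leq(n\diam(T))^{O(1)}$.
\item[(ii)] {\rm\cite{BGT11,PS16}} If $T$ has Lie rank $r$, then $\diam(T)\leq(\log|T|)^{O_r(1)}$.
\item[(iii)] {\rm\cite{HS14}} If $H$ is transitive of degree $n$, then $\diam(H)\leq\exp(O((\log n)^5))$.
\item[(iv)] {\rm\cite{EMST26}} If $H$ is solvable of exponent $e$, then $\diam(H)\ll e(\log|H|)^8$.
\item[(v)] {\rm\cite{EMST26}} If Babai's conjecture holds and $H$ is transitive of degree $n$, then $\diam(H)\leq n^{O(1)}$.
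\end{itemize}
\end{theorem}

We also use two standard consequences of the classification: $\Out(T)$ is solvable, and $|\Out(T)|\ll\log|T|$.

\begin{proposition}\label{propDelta}
Let $G$ be a non-solvable finite group.
\begin{itemize}
\item[(a)] If Babai's conjecture holds, then $\delta(G)\leq(\log|G|)^{O(1)}$.
\item[(b)] If every non-abelian chief factor is a product of at most $r$ simple groups of Lie rank at most $r$, then $\delta(G)\leq(\log|G|)^{O_r(1)}$.
\item[(c)] If every non-abelian composition factor is alternating or of Lie rank at most $r$, then $\delta(G)\leq\exp(O_r((\log\log|G|)^5))$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $B=T^n$ be a non-abelian chief factor, so that $n<L$. Let $Q=G/C_G(B)$, which we view as a subgroup of $\Aut(B)$ containing $B$, and let $Q_0=Q\cap\Aut(T)^n$. Then $Q/Q_0$ is transitive of degree $n$, and $Q_0/B\leqslant\Out(T)^n$ is solvable of exponent $O(L)$. By (\ref{eqExt}) and Theorem~\ref{thKnown}(i) and (iv), both $\diam(B)$ and $\diam(Q)$ are at most
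$$ \big(L\diam(T)\,(1+\diam(Q/Q_0))\big)^{O(1)}. $$
Now (a) follows from Theorem~\ref{thKnown}(v). For (b), use (ii) and $|Q/Q_0|\leq r!$. For (c), use (ii) and (iii), noting that $T=\Alt(m)$ implies $m\leq L$.
\end{proof}

\subsection{Proof of Theorem~\ref{thGap}}

\begin{proof}[Proof of Theorem~\ref{thGap}]
(a) There is a normal subgroup $K$ of finite index in $\Gamma$ with $K/K'$ infinite. Then $\Gamma/K'$ is infinite and virtually abelian, so by Lemma~\ref{lemCry} it has a crystallographic quotient $E$, with translation subgroup $\Lambda\cong\Z^d$. The ball of radius $n\geq1$ in $E$ has $O_{E,S}(n^d)$ elements. So the finite quotients $G=E/m\Lambda$ satisfy $\diam(G,S)\gg_{E,S}|G|^{1/d}$, and any $\alpha<1/d$ works.

(b) Let $R$ bound the lengths of the relators in a presentation of $\Gamma$ on $S$. For every finite quotient $G$ of $\Gamma$, the group $G_R$ is a quotient of $\Gamma$. Crystallographic groups are virtually indicable, so $G_R$ has no crystallographic quotient and $\crad(G,S)<R$. The claim follows from Theorem~\ref{thMain} and Proposition~\ref{propDelta}(a).
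\end{proof}

We finish by showing that the finite presentation is needed.

\begin{example}\label{exFG}
Let $\varepsilon(x)>0$ tend to $0$ as $x\to\infty$. We construct a finitely generated group, not virtually indicable, with arbitrarily large finite solvable quotients $G$ of diameter at least $|G|^{\varepsilon(|G|)}$.

Let $P$ be an infinite, finitely generated, residually finite $2$-group, such as Grigorchuk's group \cite{Gri80}. Let $P_n$ be its quotients by a descending chain of finite-index normal subgroups with trivial intersection, and put $k_n=|P_n|$. Write $D_m$ for the dihedral group of order $2m$, and let $Q_n=D_{m_n}\wr P_n$, where $m_n\geq\max\{2,k_n\}$. This solvable group is generated by the generators of $P$ and the two standard reflections in one fixed coordinate. For these generators the diameter is at least
$$ m_n\geq|Q_n|^{1/(3k_n)}, $$
which is at least $|Q_n|^{\varepsilon(|Q_n|)}$ if $m_n$ is chosen large enough. Let $\Gamma\leqslant\prod_nQ_n$ be generated by the corresponding diagonal elements, so that every $Q_n$ is a quotient of $\Gamma$.

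A given word is trivial in $D_\infty\wr P$ if and only if it is trivial in $Q_n$, once $n$ is large. So $\Gamma$ maps onto $D_\infty\wr P$ with locally finite kernel. Suppose that $\Gamma$ is virtually indicable. As in the proof of (a), it has a crystallographic quotient $E$. The torsion normal subgroups of $E$ are trivial, so $E$ is a quotient of $D_\infty\wr P$.

In any finite quotient of $D_\infty\wr P$, two distinct coordinate copies of $D_\infty$ have the same image. They commute, so the base group has abelian image. Since $E$ is residually finite, the image of the base group in $E$ is abelian too. It is generated by elements of order at most $2$, so it is a torsion normal subgroup and hence trivial. Then $E$ is a quotient of the torsion group $P$, which is absurd.
\end{example}

\begin{thebibliography}{EMST26}

\bibitem[BS92]{BS92} L.~Babai and \'A.~Seress, \emph{On the diameter of permutation groups}, European J. Combin. \textbf{13} (1992), 231--243.

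\bibitem[BGT11]{BGT11} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011), 774--819.

\bibitem[BT16]{BT16} E.~Breuillard and M.~Tointon, \emph{Nilprogressions and groups with moderate growth}, Adv. Math. \textbf{289} (2016), 1008--1055.

\bibitem[DS93]{DS93} P.~Diaconis and L.~Saloff-Coste, \emph{Comparison techniques for random walk on finite groups}, Ann. Probab. \textbf{21} (1993), 2131--2156.

\bibitem[EMST26]{EMST26} S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey, \emph{Diameter bounds for arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem[ES26]{ES26} S.~Eberhard and L.~Sabatini, \emph{Expanding groups with large diameter}, arXiv:2602.13582.

\bibitem[Gla89]{Gla89} S.~P.~Glasby, \emph{The composition and derived lengths of a soluble group}, J. Algebra \textbf{120} (1989), 406--413.

\bibitem[Gri80]{Gri80} R.~I.~Grigorchuk, \emph{On Burnside's problem on periodic groups}, Funct. Anal. Appl. \textbf{14} (1980), 41--43.

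\bibitem[Hel08]{Hel08} H.~A.~Helfgott, \emph{Growth and generation in $\mathrm{SL}_2(\Z/p\Z)$}, Ann. of Math. \textbf{167} (2008), 601--623.

\bibitem[HS14]{HS14} H.~A.~Helfgott and \'A.~Seress, \emph{On the diameter of permutation groups}, Ann. of Math. \textbf{179} (2014), 611--658.

\bibitem[KV17]{KV17} A.~Khukhro and A.~Valette, \emph{Expanders and box spaces}, Adv. Math. \textbf{314} (2017), 806--834.

\bibitem[Kon92]{Kon92} S.~V.~Konyagin, \emph{Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. \textbf{198} (1992), 111--124.

\bibitem[Lac06]{Lac06} M.~Lackenby, \emph{Heegaard splittings, the virtually Haken conjecture and Property $(\tau)$}, Invent. Math. \textbf{164} (2006), 317--359.

\bibitem[Mil68]{Mil68} J.~Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. \textbf{2} (1968), 447--449.

\bibitem[PS16]{PS16} L.~Pyber and E.~Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016), 95--146.

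\bibitem[Sab26]{Sab26} L.~Sabatini, \emph{Cayley graphs of quasirandom groups}, arXiv:2606.03801.

\bibitem[Wil11]{Wil11} J.~S.~Wilson, \emph{The gap in the growth of residually soluble groups}, Bull. Lond. Math. Soc. \textbf{43} (2011), 576--582.

\end{thebibliography}

\end{document}
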